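\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The minimal diameter of closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A closed hyperbolic $d$-manifold of volume $V$ has diameter at least
$(\log V)/(d-1)-O(1)$. This bound is known to be asymptotically sharp for
surfaces. We prove that it is asymptotically sharp in every dimension $d\ge3$,
by constructing manifolds of diameter at most $(\log V+\log\log V)/(d-1)+O(1)$.
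They can be found among the finite covers of any given closed hyperbolic
$3$-manifold, and the corresponding statement holds for every non-elementary
virtually compact special hyperbolic group. The covers are random, and short
paths in them are found by matching a forward and a backward branching
exploration. We also show that the number of closed hyperbolic $d$-manifolds of
diameter at most $D$ is $\exp\exp\{(d-1)D+O(\log D)\}$.
\end{abstract}

\noindent{\bf Keywords.} Hyperbolic manifolds, diameter, random covers,
branching approximation, hyperbolic groups

\medskip\noindent
{\bf Mathematics Subject Classification.} 57K32, 57M10, 20F67, 60C05

\section{Introduction}\label{intro}

Budzinski, Curien \& Petri (2021) proved that the least diameter of a closed
hyperbolic surface of genus $g$ is asymptotic to $\log g$. The problem that they
solved arises in every dimension; see Petri (2020) for a survey of extremal
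problems of this kind. Taking all manifolds to be connected and orientable,
write
\[
 \Delta_d(V):=\inf\{\diam M:\ M\text{ a closed hyperbolic $d$-manifold},\
 \vol M\ge V\}.
\]
A manifold of diameter $D$ is the image of a ball of radius $D$ in $\HH^d$, whose
volume is $O(e^{(d-1)D})$. Hence
\begin{equation}\label{volume-bound}
 (d-1)\Delta_d(V)\ \ge\ \log V-O(1).
\end{equation}
For $d=2$, Mathien \& Petri (2026) showed that the excess over this bound is at
most $25\log\log V+O(1)$, and Cai \& Luo (2026) showed that the bound is attained
to first order among the covers of any fixed closed hyperbolic surface. For
$d\ge3$, covers with a uniform spectral gap give $\Delta_d(V)=O(\log V)$ (Brooks
1988). As far as we know, however, it has not been decided for any $d\ge3$
whether the constant in \eqref{volume-bound} is the right one.

The same uncertainty affects the number $\NN_d(D)$ of isometry classes of closed
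hyperbolic $d$-manifolds of diameter at most $D$. Building on Burger, Gelander,
Lubotzky \& Mozes (2002), Young (2005) proved that, for some $a_d>0$ and all
large $D$,
\begin{equation}\label{young}
 a_dD\ \le\ \log\log\NN_d(D)\ \le\
 \begin{cases}5D+O(\log D),&d=3,\\ (d-1)D+O(\log D),&d\ge4.\end{cases}
\end{equation}
Petri (2017) obtained a lower bound of the same form for commensurability
classes. The constant $a_d$ can only approach $d-1$ if there are very many
manifolds that nearly attain \eqref{volume-bound}.

We determine both constants. For every $d\ge3$, Corollary~\ref{minimal} gives
\begin{equation}\label{result-1}
 (d-1)\Delta_d(V)\ \le\ \log V+\log\log V+O(1),
\end{equation}
and Theorem~\ref{counting} gives
\begin{equation}\label{result-2}
 \log\log\NN_d(D)\ =\ (d-1)D+O(\log D).
\end{equation}
The manifolds in \eqref{result-1} are finite covers of a single manifold, which
can be any closed hyperbolic manifold if $d=3$. More generally, if a
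non-elementary hyperbolic group is virtually compact special, and acts
geometrically on a space with growth exponent $h$, then it has subgroups of
arbitrarily large index $N$ whose quotient spaces have diameter at most
$h^{-1}(\log N+\log\log N)+O(1)$ (Theorem~\ref{covers}).

Our method follows the idea by which Barbour \& Reinert (2013) derived the course
of an epidemic in a population of size $N$. They grow one branching process
forward from the source of the infection and another backward from a target,
stopping each at a size of about $\sqrt N$. Individuals that result from repeated
labels, which they call ghosts, are then still rare, and the chance that the two
processes meet is given by a birthday calculation. For the diameter of random
regular graphs, an argument of this type goes back to Bollob\'as \& Fernandez de
la Vega (1982), and \eqref{result-1} is the analogue of their bound.

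The free group on two generators $a,s$ shows informally how the argument runs.
Let the generators act on $N$ points as independent uniform permutations, and fix
two points $x,y$. Apart from ghosts, the reduced words of length $r$ lead from
$x$ to a set $F$, and from $y$ to a set $F'$, each of size $m\asymp3^r$. The
values of $s$ on most of $F$, and of $s^{-1}$ on most of $F'$, have not been
looked at. The probability that $s$ sends no point of $F$ into $F'$ is therefore
at most $\exp(-cm^2/N)$. If $m$ is a large multiple of $\sqrt{N\log N}$, this is
$o(N^{-2})$, and all pairs $x,y$ are joined by paths of length at most
\[
 2r+1\ =\ (\log N+\log\log N)/\log3+O(1).
\]

The generators of a manifold group cannot be given independent permutations,
because they satisfy relations. One can instead cut a cover along hypersurfaces,
take many copies of a resulting block, and glue them together at random. For a
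fixed block, though, distinct geodesics become identified, and the growth rate
falls below $d-1$. For surfaces, Budzinski, Curien \& Petri reduce this loss by
using pairs of pants with long boundaries, and Mathien \& Petri let the
boundaries grow with the genus. When $d\ge3$, rigidity prevents us from deforming
the blocks. We enlarge them by reduction modulo a prime, as in Lubotzky's (1996)
construction of virtually free quotients of lattices.

Two facts make this sufficient. First, most geodesics of length $r$ never travel
further than $O(\log r)$ between successive crossings of the hypersurfaces.
Secondly, all the exits within such a distance can be kept distinct in a block
whose size is only a power of $r$. Since $r\asymp\log N$, the blocks are too small
to disturb the birthday calculation, and yet only a constant factor is lost from
the growth. We carry out the argument for a class of hyperbolic groups in
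Section~\ref{basic}. In Section~\ref{manifolds}, we check that the class contains
the groups that we need, and in Section~\ref{count} we prove \eqref{result-2}.

\section{The random cover}\label{basic}

\subsection{The branching structure}\label{branching}

Let $\G$ be a torsion-free, non-elementary hyperbolic group. Suppose that it acts
\emph{geometrically} on a proper geodesic metric space $X$; that is, properly,
cocompactly and by isometries. Then $X$ is Gromov hyperbolic. Fix $o\in X$ and
write $|g|:=\dist(o,go)$, so that $|g^{-1}|=|g|$ and $|gg'|\le|g|+|g'|$. The
orbit map is a quasi-isometry from any word metric on $\G$ to $X$. For these
facts, and for the Morse lemma, see Bridson \& Haefliger (1999). The letters
$c,K$ in inequalities denote positive constants that may change from line to
line, and that depend only on the data fixed in this subsection.

By Coornaert (1993, Th\'eor\`eme 7.2), each non-elementary quasiconvex subgroup
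$P\le\G$ has an exponent $h_P>0$ such that
\begin{equation}\label{growth}
 ce^{h_Pr}\ \le\ \#\{g\in P:|g|\le r\}\ \le\ Ke^{h_Pr},\qquad r\ge0.
\end{equation}
We write $h:=h_\G$. If $X=\HH^d$, then $h=d-1$. Call a subgroup of $\G$
\emph{rational} if it is the stabilizer of a vector in some finite-dimensional
linear representation of $\G$ over $\QQ$.

\medskip\noindent{\bf Assumptions}
\begin{enumerate}
\item The group $\G$ is an HNN extension
\[
 \G=\langle A,s\mid s^{-1}\gamma s=\theta(\gamma),\ \gamma\in C\rangle,
\]
where $C\le A$, the homomorphism $\theta\colon C\to A$ is injective, and $C$ is
quasiconvex in $\G$.
\item The subgroup $C$ is rational in $\G$.
\end{enumerate}

\noindent{\bf Remark.} In the main example, $\G$ is the fundamental group of a
closed hyperbolic manifold, $C$ is that of a non-separating totally geodesic
hypersurface, and $A$ is that of its complement.

\medskip
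Put $C_+:=C$ and $C_-:=s^{-1}Cs$, so that $C_\e s^\e=s^\e C_{-\e}$ for $\e=\pm1$.
In a splitting of a hyperbolic group over quasiconvex subgroups, the vertex groups
are quasiconvex (Bowditch 1998, Proposition 1.2). Thus $A$ is quasiconvex, and in
particular finitely generated. The growth gap in the next lemma is of a known
kind; see Dal'Bo, Otal \& Peign\'e (2000) and Dahmani, Futer \& Wise (2019).

\begin{lemma}\label{gap}
Both $C_+$ and $C_-$ have infinite index in $A$, and there is an $\alpha\in(0,h)$
such that
\begin{equation}\label{A-growth}
 \#\{a\in A:|a|\le r\}\ \le\ Ke^{\alpha r},\qquad r\ge0.
\end{equation}
\end{lemma}

\begin{proof}
The group $A$ is infinite, since otherwise it would be trivial and $\G$ would be
cyclic. Suppose that $[A:C]<\infty$. Then $C$ is infinite, and $C\cap s^{-1}Cs$ has
finite index in $s^{-1}Cs$. By conjugation and induction,
$\bigcap_{i=0}^js^{-i}Cs^i$ has finite index in $s^{-j}Cs^j$, and so is infinite,
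for every $j$. The cosets $s^{-i}C$ are distinct. But Gitik, Mitra, Rips \& Sageev
(1998) proved that, for $C$ quasiconvex, there is a bound on the number of distinct
cosets $g_iC$ for which $\bigcap_ig_iCg_i^{-1}$ is infinite. Hence
$[A:C_+]=\infty$. The argument for $C_-$ is the same, with $s^{-1}$ in place of $s$.

If $A$ is cyclic, it grows linearly, and $\alpha=h/2$ will do. Otherwise, it is
non-elementary. Since $A$ is quasiconvex and of infinite index in $\G$, there is a
$\tau\ne1$ such that $\langle A,\tau\rangle=A*\langle\tau\rangle$ (Arzhantseva
2001, Theorem 1). The products $a_1\tau a_2\tau\cdots a_j\tau$, for $j\ge1$ and
$a_i\in A$, are thus all distinct. For $u>h$, it follows that
\[
 \sum_{j\ge1}\Bigl(e^{-u|\tau|}\sum_{a\in A}e^{-u|a|}\Bigr)^j
 \ \le\ \sum_{g\in\G}e^{-u|g|}\ <\ \infty .
\]
So $\sum_{a\in A}e^{-u|a|}<e^{u|\tau|}$, and letting $u\downarrow h$ shows that
$\sum_{a\in A}e^{-h|a|}<\infty$. By \eqref{growth}, the series
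$\sum_{a\in A}e^{-h_A|a|}$ diverges. Hence $\alpha:=h_A<h$.
\end{proof}

A group is never the union of two proper subgroups, so we can fix
$\beta\in A\setminus(C_+\cup C_-)$. We also fix $t_1,\dots,t_{10}\in A$ such that
the cosets $t_iC_+$ are distinct.

The role of the branching process is taken by the Bass--Serre tree $T$ of the HNN
extension (Serre 1980). Its vertices are the cosets $gA$. The edges at the vertex
$gA$ correspond bijectively to its \emph{ports}, which are the pairs $(\e,gaC_\e)$
with $a\in A$ and $\e=\pm1$. The edge that leaves $gA$ by the port $(\e,gC_\e)$
arrives at $gs^\e A$ by the port $(-\e,gs^\e C_{-\e})$. We root $T$ at
$\varnothing:=A$, write $v^-$ for the parent of $v$, and write $v\preceq w$ if $v$
is equal to $w$ or is an ancestor of $w$.

For $v\ne\varnothing$, let $(-\e_v,E_v)$ be the port by which the edge from $v^-$
arrives at $v$. Choose $g_v\in E_v$ with $|g_v|$ minimal, and put
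$g_\varnothing:=1$. Then $v=g_vA$, and
\begin{equation}\label{recursion}
 g_v=g_{v^-}\,a_v\,s^{\e_v}\qquad\text{for some }a_v\in A.
\end{equation}
The edge to $v$ leaves $v^-$ by the port $(\e_v,g_{v^-}a_vC_{\e_v})$. We first show
that lengths are nearly additive along lines of descent.

\begin{lemma}\label{additive}
There is a constant $\kappa\ge0$ such that, if $v\preceq w$ and $g\in w$, then
\[
 |g|\ \ge\ |g_v|+|g_v^{-1}g|-\kappa .
\]
\end{lemma}

\begin{proof}
We may suppose that $v\ne\varnothing$. Generate $\G$ by $s$ and finitely many
generators of $A$. A word geodesic from $1$ to $g$ projects to a walk in $T$ from
$\varnothing$ to $w$. This walk crosses the edge from $v^-$ to $v$, so the word
geodesic contains an element $f\in E_v$. By the Morse lemma,
\begin{equation}\label{morse}
 |g|\ \ge\ |f|+|f^{-1}g|-K .
\end{equation}

The set $E_vo$ is a translate of $C_+o$ or of $C_-o$, and so is
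$\kappa_1$-quasiconvex, with $\kappa_1$ independent of $v$. By hyperbolicity, there
is a point $z$ of $[g_vo,fo]$ that is within $\delta$ of both $[o,g_vo]$ and
$[o,fo]$, where $\delta$ depends only on $X$. Since $z$ is within $\kappa_1$ of
$E_vo$, the minimality of $|g_v|$ gives $\dist(o,z)\ge|g_v|-\kappa_1$. Since $z$ is
within $\delta$ of $[o,g_vo]$, it follows that $\dist(z,g_vo)\le\kappa_1+2\delta$.
Thus $g_vo$ is within $\kappa_1+3\delta$ of $[o,fo]$, and
\[
 |f|\ \ge\ |g_v|+|g_v^{-1}f|-2(\kappa_1+3\delta).
\]
Combine this with \eqref{morse} and the triangle inequality.
\end{proof}

We now find a subtree that has the full growth of $\G$, up to a constant factor,
but in which all the steps $a_v$ are short. Put
\begin{equation}\label{R-def}
 R=R(r):=\frac{2\log r}{h-\alpha}.
\end{equation}

\begin{lemma}\label{frontier}
There is a $c_0>0$ such that, for all large $r$, there are a set $L$ of non-root
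vertices of $T$ and an element $\beta_0\in\{1,\beta\}$ with the following
properties:
\begin{enumerate}
\item[\rm(a)] $\#L\ge c_0e^{hr}$, and no member of $L$ is an ancestor of another;
\item[\rm(b)] $|g_w|\le r$ for all $w\in L$;
\item[\rm(c)] $|a_v|\le R$ whenever $\varnothing\ne v\preceq w$ for some $w\in L$;
\item[\rm(d)] no line of descent to $L$ leaves the root by the port
$(-1,\beta_0C_-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|g|\le r-\kappa$ and $w=gA$, then $g_w^{-1}g\in A$, and
$|g_w|+|g_w^{-1}g|\le r$ by Lemma~\ref{additive}. Hence \eqref{growth} and
\eqref{A-growth} give
\[
 ce^{hr}\ \le\sum_{w:\,|g_w|\le r}e^{\alpha(r-|g_w|)} .
\]
The elements $g_w$ are distinct. So, for any integer $b\ge1$, the terms with
$|g_w|\le r-b$ contribute at most
\[
 K\sum_{j\ge b}e^{h(r-j)}e^{\alpha(j+1)}\ \le\ Ke^{hr}e^{-(h-\alpha)b}.
\]
Fix $b$ so large that this is at most half of the lower bound. Each remaining term
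is at most $e^{\alpha b}$, and so $L_0:=\{w:r-b<|g_w|\le r\}$ has at least
$ce^{hr}$ members. It does not contain the root once $r>b$.

Suppose that $w\in L_0$, and that $|a_v|>R$ for some non-root $v\preceq w$. By
\eqref{recursion}, we have $g_w=g'a_vs^{\e_v}g''$, where $g':=g_{v^-}$ and
$g'':=g_v^{-1}g_w$. Two applications of Lemma~\ref{additive} give
\[
 |g'|+|a_v|+|g''|\ \le\ r+2\kappa+|s| .
\]
Sum over the integer parts $i$ of $|g'|$ and $j$ of $|a_v|$, using \eqref{growth}
for $g'$ and $g''$, and \eqref{A-growth} for $a_v$. The number of such $w$ is at
most
\[
 K\sum_{0\le i\le r+K}\ \sum_{j\ge R-1}e^{hi}e^{\alpha j}e^{h(r-i-j)}
 \ \le\ Kre^{hr}e^{-(h-\alpha)R}\ =\ Ke^{hr}/r .
\]
Removing these vertices from $L_0$ secures (b) and (c), and leaves at least
$ce^{hr}$ vertices.

If $v,w\in L_0$ and $v\preceq w$, then $|g_v^{-1}g_w|\le b+\kappa$ by
Lemma~\ref{additive}. Each member of $L_0$ is thus comparable to a bounded number of
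others, and a greedy selection retains a fixed proportion of the remaining
vertices, no two of them comparable. Finally, the ports $(-1,C_-)$ and
$(-1,\beta C_-)$ of the root are distinct, so one of them leads to at most half of
the retained vertices. Discarding those gives (d).
\end{proof}

\subsection{Approximating $A$ by a finite group}\label{finite}

Assumption 2 is used only in the following lemma, which is a standard form of
effective separability; compare Louder, McReynolds \& Patel (2017).

\begin{lemma}\label{separate}
For each $R\ge1$, there is a homomorphism $\pi$ from $\G$ to a group of order at
most $e^{KR}$ such that, for $\e=\pm1$,
\begin{equation}\label{sep}
 |g|\le2R\ \text{ and }\ \pi(g)\in\pi(C_\e)\quad\text{imply}\quad g\in C_\e .
\end{equation}
\end{lemma}

\begin{proof}
Let $C_+$ be the stabilizer of $\xi_+$ under $\rho\colon\G\to GL_\nu(\QQ)$. Then
$C_-$ is the stabilizer of $\xi_-:=\rho(s)^{-1}\xi_+$. After scaling, both vectors
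are integral. Let $Q$ be a common denominator for the matrices that represent a
finite symmetric generating set. Every $g$ with $|g|\le2R$ has word length at most
$\ell:=\lceil KR\rceil$. Hence $Q^\ell(\rho(g)\xi_\e-\xi_\e)$ is an integer vector
whose entries are bounded in modulus by $e^{K'R}$, for a constant $K'$, and it is
non-zero if $g\notin C_\e$. Choose a prime $p$ with
\[
 \max\{Q,e^{K'R}\}\ <\ p\ \le\ 2\max\{Q,e^{K'R}\},
\]
and let $\pi$ be the reduction of $\rho$ modulo $p$. Its image has order at most
$p^{\nu^2}$. The group $\pi(C_\e)$ fixes $\xi_\e$ modulo $p$, whereas $\pi(g)$ does
not if $|g|\le2R$ and $g\notin C_\e$.
\end{proof}

We can now define the model. Given a large integer $n$, put
\begin{equation}\label{parameters}
 m:=\bigl\lceil5\sqrt{n\log n}\,\bigr\rceil,\qquad
 r:=\frac{\log n+\log\log n}{2h}+r_0,
\end{equation}
where the constant $r_0$ is such that $c_0e^{hr}\ge2m$. Take $L$ from
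Lemma~\ref{frontier}, and discard vertices until $\#L=2m$. Let $U$ be the subtree
consisting of $L$ and all its ancestors; its set of leaves is $L$. The depth of
$w\in L$ is at most the word length of $g_w$, so $U$ has depth $O(\log n)$. With $R$
as in \eqref{R-def}, we take $n$ so large that $\beta,t_1,\dots,t_{10}$ have length
at most $R$.

Let $\pi$ be as in Lemma~\ref{separate}, and put
\[
 k:=\#\pi(A),\qquad q:=\#\pi(C_+)=\#\pi(C_-),\qquad
 B:=\lceil n/k\rceil,\qquad N:=Bk .
\]
Since $R=O(\log\log n)$, we have
\begin{equation}\label{sizes}
 q\le k\le(\log n)^K,\qquad n\le N\le n+(\log n)^K,\qquad \#U\le N^{1/2+o(1)} .
\end{equation}
Let $A$ act on the right on $\Omega:=\{1,\dots,B\}\times\pi(A)$, by multiplication
in the second coordinate. We call the $A$-orbits \emph{blocks}, and the
$C_\e$-orbits \emph{$\e$-ports}. They have sizes $k$ and $q$ respectively. Ports of
opposite signs are always regarded as different. Since $\pi(A)$ acts freely,
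\eqref{sep} shows that, for $z\in\Omega$ and $a,a'\in A$ of length at most $R$,
\begin{equation}\label{distinct}
 aC_\e\ne a'C_\e\quad\text{implies}\quad zaC_\e\ne za'C_\e .
\end{equation}

A \emph{gluing} is a bijection $\sigma\colon\Omega\to\Omega$ such that
$\sigma(z\gamma)=\sigma(z)\theta(\gamma)$ for all $z\in\Omega$ and $\gamma\in C$.
By the presentation in Assumption 1, the rule $zs:=\sigma(z)$ then extends the
action of $A$ to an action of $\G$. Now $\theta$ induces an isomorphism from
$\pi(C_+)$ to $\pi(C_-)$, namely conjugation by $\pi(s)$. A gluing therefore
consists of a matching of the positive ports with the negative ports, together with
one of $q$ equivariant bijections for each matched pair. Such a bijection is
determined by the image of one point, which can be any point of the other port. In
particular, there are $(N/q)!\,q^{N/q}$ gluings.

We choose $\sigma$ uniformly at random, and reveal it one matched pair at a time.
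The description above gives the following property.
\begin{quote}
(P)\quad Given everything that has been revealed, if the $\e$-port of $z$ is
unrevealed, then $zs^\e$ is uniformly distributed on the union of the unrevealed
$(-\e)$-ports.
\end{quote}

\subsection{Controlling the collisions}\label{collisions}

Fix $x,y\in\Omega$. We attempt to lay out five copies of $U$ from each of them. The
five \emph{forward} copies have starting points $xt_1,\dots,xt_5$. By
\eqref{distinct}, these lie in distinct positive ports, as do
$yt_1,\dots,yt_{10}$. We can therefore choose five of the latter as the starting
points of the \emph{backward} copies, in such a way that all ten starting points lie
in distinct positive ports.

In a copy with starting point $z$, the vertex $v$ is assigned the position
$z_v:=zs\beta_0^{-1}g_v$. By \eqref{recursion},
\[
 z_\varnothing=zs\beta_0^{-1},\qquad z_v=z_{v^-}a_vs^{\e_v}.
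\]
The \emph{gate} of $v$ is the port that has to be revealed in order to find $z_v$.
This is the positive port of $z$ if $v=\varnothing$, and the $\e_v$-port of
$z_{v^-}a_v$ otherwise. The port matched with the gate is the \emph{entrance} of
$v$; it is $z_\varnothing\beta_0C_-$ or $z_vC_{-\e_v}$, respectively. The
\emph{terminal} of a leaf $w$ is the point $z_w\beta$. Its \emph{terminal port} is
the positive port of this point in a forward copy, and the negative port in a
backward copy.

As in Budzinski, Curien \& Petri (2021), we explore in two phases. Call a vertex
$v$ \emph{heavy} if there are at least $N^{2/5}$ leaves $w\succeq v$, and
\emph{light} otherwise. We treat first the heavy vertices of all ten copies and then
the light ones, in a fixed order in which parents precede their children. A block is
\emph{visited} if it contains $x$, $y$, or a position that has already been found.
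When the turn of $v$ comes, there are three possibilities.
\begin{enumerate}
\item[(i)] The parent of $v$ is a ghost, or the gate of $v$ has already been
revealed. Then $v$ is declared a \emph{ghost}, and nothing is revealed.
\item[(ii)] Case (i) does not apply, we reveal the gate, and $z_v$ lies in a block
that was already visited. This is a \emph{collision}, and $v$ is declared a ghost.
\item[(iii)] Case (i) does not apply, we reveal the gate, and $z_v$ lies in a new
block. Then $v$ is \emph{real}.
\end{enumerate}
A leaf is \emph{live} if it is real and its terminal port is still unrevealed when
the exploration ends.

\begin{lemma}\label{live}
With probability $1-o(N^{-2})$, uniformly in $x$ and $y$, some forward copy and some
backward copy each have at least $m$ live leaves.
\end{lemma}

\begin{proof}
Real vertices occupy distinct blocks, which differ from those of $x$ and $y$.
Consider the gates of the ten roots, the gates of the children of real vertices, the
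entrances of real vertices, and the terminal ports of real leaves. We claim that
these ports are all distinct. For the gates of the roots, this was arranged above.
Those in the block of a real vertex $v$ have the form $z_vaC_\e$ with $|a|\le R$, by
Lemma~\ref{frontier}(c). The corresponding pairs $(\e,aC_\e)$ are distinct, because
different edges of $T$ at $v$ use different ports, because of
Lemma~\ref{frontier}(d) if $v$ is a root, and because $\beta\notin C_\pm$ if $v$ is
a leaf. The claim now follows from \eqref{distinct}.

Consequently, a gate on this list can be revealed before its turn, or a terminal
port on the list can be revealed at all, only as the entrance of a vertex at which a
collision occurs. Charge each collision with at most two vertices: the vertex at
which it occurs, and the vertex, if any, whose gate or terminal port it reveals in
this way. Every leaf $w$ that is not live satisfies $w\succeq v$ for some charged
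vertex $v$. Indeed, if $w$ is real, it is itself charged, and otherwise the first
ghost on its line of descent is charged. A collision in the second phase is charged
only with light vertices, since the heavy vertices have all had their turn and the
leaves are light.

It remains to count the collisions. By \eqref{sizes}, the unrevealed ports of each
sign cover at least $N/2$ points throughout. After $j$ turns, at most $j+2$ blocks
have been visited. By (P), the conditional probability of a collision at the next
turn is thus at most $2(j+2)k/N$.

At each depth, $U$ has at most $2mN^{-2/5}$ heavy vertices. The first phase
therefore has at most $N^{1/10+o(1)}$ turns, and the probability that it contains
three or more collisions is at most
\[
 \bigl(N^{1/10+o(1)}\cdot N^{-9/10+o(1)}\bigr)^3\ =\ N^{-12/5+o(1)} .
\]
The whole exploration has at most $N^{1/2+o(1)}$ turns, each with conditional
collision probability at most $N^{-1/2+o(1)}$. With $j:=\lceil N^{1/20}\rceil$, the
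probability of $j$ or more collisions is at most $(N^{o(1)})^j/j!=o(N^{-2})$.

Suppose that neither event occurs. The collisions of the first phase are then
charged with at most four vertices, so some forward copy and some backward copy
contain none of these. In each such copy, the number of leaves that are not live is
at most $2jN^{2/5}=o(m)$, out of $2m$ in all.
\end{proof}

\subsection{Main theorem}\label{main-theorem}

After the exploration, there are $m$ terminals within distance $r+O(1)$ of $x$, and
$m$ within the same distance of $y$, whose ports have yet to be matched. It remains
to show that one more application of $s$ joins the two sets.

\begin{theorem}\label{main}
Under Assumptions 1 and 2, there is a constant $K$ such that the following holds
with probability tending to $1$ as $n\to\infty$. The action of $\G$ on $\Omega$ is
transitive, and the stabilizer $H$ of a point, which has index
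$N\in[n,\,n+(\log n)^K]$, satisfies
\begin{equation}\label{main-bound}
 \log N-K\ \le\ h\diam(H\backslash X)\ \le\ \log N+\log\log N+K .
\end{equation}
\end{theorem}

\noindent{\bf Remark.} The lower bound holds for every subgroup of index $N$.

\begin{proof}
Fix $x,y\in\Omega$, and condition on an outcome of the exploration for which the
conclusion of Lemma~\ref{live} holds. Let $F$ be the set of terminals of $m$ live
forward leaves, and $F'$ that of $m$ live backward leaves. The points of $F$ lie in
distinct unrevealed positive ports, and those of $F'$ lie in distinct unrevealed
negative ports.

Reveal $fs$ in turn for $\lfloor m/2\rfloor$ of the points $f\in F$. Each step uses
one negative port, so at each step at least $m/2$ points of $F'$ still lie in
unrevealed negative ports. By (P), each step has conditional probability at least
$m/(2N)$ of giving $fs\in F'$. For large $n$, the probability that no step does so
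is at most
\[
 \Bigl(1-\frac m{2N}\Bigr)^{\lfloor m/2\rfloor}
 \ \le\ \exp\Bigl(-\frac{m^2}{5N}\Bigr)\ \le\ N^{-4},
\]
by \eqref{parameters} and \eqref{sizes}. If $fs\in F'$, then
\[
 x\,(t_is\beta_0^{-1}g_w\beta)\,s\ =\ y\,(t_js\beta_0^{-1}g_{w'}\beta)
\]
for some $i,j$ and some $w,w'\in L$. By Lemma~\ref{frontier}(b), it follows that
$y=xg$ for some $g\in\G$ with $|g|\le2r+K$. The probability that there is no such
$g$ is thus $o(N^{-2})$. Summing over $x$ and $y$, with probability $1-o(1)$ there
is such a $g$ for every pair. In particular, the action is then transitive.

Suppose that this is the case, and let $H$ be the stabilizer of $x_0$. Given
$g_1,g_2\in\G$, choose $g$ with $|g|\le2r+K$ and $x_0g_1g=x_0g_2$. Then
$\gamma:=g_1gg_2^{-1}$ belongs to $H$, and $\dist(g_1o,\gamma g_2o)=|g|$. Every
point of $X$ is within a bounded distance of $\G o$, so
$\diam(H\backslash X)\le2r+K$. In view of \eqref{parameters}, this is the upper
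bound in \eqref{main-bound}.

For the lower bound, each of the $N$ cosets $Hg$ contains an element of length at
most $\diam(H\backslash X)$. Now apply \eqref{growth}.
\end{proof}

\section{Applications}\label{applications}

\subsection{Hyperbolic manifolds and special groups}\label{manifolds}

A group is \emph{virtually compact special} if it has a subgroup of finite index
that is the fundamental group of a compact special cube complex, in the sense of
Haglund \& Wise (2008). Agol (2013) proved that this is true of every hyperbolic
group that acts geometrically on a CAT(0) cube complex. By the work of Kahn \&
Markovic (2012) and Bergeron \& Wise (2012), these include the fundamental groups of
all closed hyperbolic $3$-manifolds.

\begin{theorem}\label{covers}
Let $\G$ be either
\begin{enumerate}
\item[\rm(a)] a non-elementary, virtually compact special hyperbolic group; or
\item[\rm(b)] the fundamental group of a closed hyperbolic $d$-manifold, $d\ge3$,
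some finite cover of which contains a closed, embedded, two-sided, totally geodesic
hypersurface.
\end{enumerate}
Let $\G$ act geometrically on a proper geodesic space $X$, with growth exponent $h$.
Then there is a constant $K$ such that, for every large $n$, some subgroup $H$ of
index $N\in[n,\,n+(\log n)^K]$ satisfies \eqref{main-bound}.
\end{theorem}

\begin{proof}
Passing to a subgroup of finite index leaves $h$ unchanged, and alters indices by a
constant factor. By Theorem~\ref{main}, it is thus enough to find a torsion-free
subgroup of finite index that satisfies Assumptions 1 and~2. We first find a
torsion-free subgroup $\G_0$ of finite index with the following property.
\begin{quote}
(S)\quad $\G_0$ acts on a tree with one orbit of edges, without inversions and
without a fixed vertex, and an edge stabilizer $C$ is quasiconvex and rational in
$\G_0$.
\end{quote}

In case (a), we use the following results of Haglund \& Wise (2008). The subgroup
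$\G_0$ can be taken to be the fundamental group of a compact non-positively curved
cube complex whose hyperplanes are embedded and two-sided. It embeds in some
$SL_\nu(\ZZ)$, and each of its quasiconvex subgroups is a retract of a subgroup of
finite index (see their Sections 6 and 7).

For each hyperplane $Y$, the group $\G_0$ acts on the tree $T_Y$ dual to the lifts
of $Y$ in the universal cover, with one orbit of edges and without inversions. An
edge stabilizer acts cocompactly on a convex hyperplane, and so is quasiconvex. The
combinatorial distance between two vertices of the universal cover is the number of
hyperplanes separating them, which is the sum of their distances in the finitely
many trees $T_Y$. Since the orbits of $\G_0$ are unbounded, some $T_Y$ has no fixed
vertex.

Let $C$ be an edge stabilizer of this tree, and let $\phi\colon\G_1\to C$ be a
retraction, with $\G_1$ of finite index in $\G_0\le SL_\nu(\ZZ)$. Let $\G_1$ act on
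the rational $\nu\times\nu$ matrices by $Z\mapsto gZ\phi(g)^{-1}$. The stabilizer of
the identity matrix $I$ is $\{g:\phi(g)=g\}=C$. In the induced representation of
$\G_0$, any element outside $\G_1$ moves $1\otimes I$ to a different summand, so the
stabilizer of $1\otimes I$ is again $C$. This proves (S) in case (a).

In case (b), let $\G_0\le O(d,1)$ be the fundamental group of the cover, and take
the hypersurface to be connected. Its lifts are disjoint hyperplanes of $\HH^d$, and
$\G_0$ acts on the dual tree with one orbit of edges and without inversions. No
vertex is fixed, because a cocompact group cannot preserve a non-empty subset of a
half-space. The stabilizer $C$ of a lift acts cocompactly on it, and so is
quasiconvex. By two-sidedness, $C$ is exactly the stabilizer of a normal vector
$\xi\in\RR^{d,1}$ to this lift. By cocompactness, $C$ fixes no non-zero vector of
$\xi^\perp$, so its fixed space is the line $\RR\xi$.

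Since $d\ge3$, local rigidity allows us to conjugate $\G_0$ so that its matrix
entries lie in a number field $E\subset\RR$ (Raghunathan 1972, Chapters VI and VII).
The fixed line of $C$ is then defined by linear equations over $E$, and we can scale
$\xi$ to lie in $E^{d+1}$. As $E^{d+1}$ is a finite-dimensional vector space over
$\QQ$, this proves (S) in case (b).

Finally, suppose that (S) holds. If the quotient graph is a loop, then $\G_0$ is an
HNN extension over $C$, as required. Otherwise $\G_0=A_1*_CA_2$, with
$A_1\ne C\ne A_2$. Reduction modulo a large prime, as in Lemma~\ref{separate}, gives
a homomorphism $\pi$ from $\G_0$ to a finite group such that $\pi(A_i)\ne\pi(C)$ for
$i=1,2$. The quotient of the tree by $\G_2:=\ker\pi$ is a finite graph whose vertices
have degrees $[\pi(A_i):\pi(C)]\ge2$, and so it contains a cycle. An edge of this
cycle does not separate the graph. Hence $\G_2$ is an HNN extension over the
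corresponding edge group $\G_2\cap gCg^{-1}$, for some $g\in\G_0$. This group is
quasiconvex, and if $C$ is the stabilizer of $\xi$, then it is the stabilizer of
$g\xi$ in $\G_2$. Thus $\G_2$ satisfies both assumptions.
\end{proof}

\begin{corollary}\label{minimal}
For every $d\ge3$, there is a constant $K_d$ such that, for all large $V$,
\[
 \log V-K_d\ \le\ (d-1)\Delta_d(V)\ \le\ \log V+\log\log V+K_d .
\]
Moreover, every closed hyperbolic $3$-manifold $M$ has finite covers $M'$ of
arbitrarily large volume with
\[
 \diam M'\ \le\ \tfrac12\log\vol M'+\tfrac12\log\log\vol M'+K_M .
\]
\end{corollary}

\begin{proof}
The lower bound is \eqref{volume-bound}. In every dimension, Millson (1976)
constructed a closed orientable hyperbolic manifold $M$ containing a closed,
embedded, two-sided, totally geodesic hypersurface. For the upper bound, apply
Theorem~\ref{covers}(b) to $M$, with $X=\HH^d$, $h=d-1$ and
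$n=\lceil V/\vol M\rceil$. The last statement follows from Theorem~\ref{covers}(a).
\end{proof}

\noindent{\bf Remark.} Theorem~\ref{covers} applies to any Riemannian metric on
these manifolds, with $h$ the volume entropy. It also applies to Schreier graphs, on
taking $X$ to be a Cayley graph. For surface groups, it supplies an error term in
the theorem of Cai \& Luo (2026). We do not know whether the term $\log\log V$ in
Corollary~\ref{minimal} is needed.

\subsection{Counting manifolds by diameter}\label{count}

Because most gluings satisfy Theorem~\ref{main}, the construction yields a large
number of manifolds. To match this number from above when $d=3$, we also have to
replace the constant $5$ in \eqref{young} by $2$. Our argument for the upper bound
works for all $d\ge3$, and recovers Young's bound when $d\ge4$.

We represent isometries of $\HH^d$ by matrices in $O(d,1)$, and take $o$ to be the
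standard base point. The Euclidean operator norm then satisfies
$\|g\|=\|g^{-1}\|=e^{|g|}$ and $\|g_1^{-1}-g_2^{-1}\|=\|g_1-g_2\|$. We use two known
facts about a closed manifold $\Lambda\backslash\HH^d$ of diameter at most $D$, where
$D\ge1$. First, for any $t>2D$, the set $S_t:=\{\gamma\in\Lambda:|\gamma|<t\}$
generates $\Lambda$, and the relations $\gamma_1\gamma_2=\gamma_3$ that hold among
its members give a presentation (Bridson \& Haefliger 1999, Theorem I.8.10).
Secondly, every closed geodesic has length at least $e^{-K_0D}$, where $K_0$ depends
only on $d$ (Reznikov 1995; see Young 2005, and Petri 2017, Lemma 2.2). In
particular,
\begin{equation}\label{discrete}
 \|\gamma-I\|\ \ge\ |\gamma|\ \ge\ e^{-K_0D}\qquad
 \text{for all }\gamma\in\Lambda\setminus\{1\}.
\end{equation}

\begin{theorem}\label{counting}
For every $d\ge3$, there is a constant $K$ such that, for all large $D$,
\[
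 D^{-K}e^{(d-1)D}\ \le\ \log\NN_d(D)\ \le\ KDe^{(d-1)D}.
\]
\end{theorem}

\begin{proof}
We begin with the lower bound. By Millson's examples and the proof of
Theorem~\ref{covers}, we can fix a closed manifold $\G\backslash\HH^d$ for which $\G$
satisfies Assumptions 1 and~2. Take $n:=\lfloor ce^{(d-1)D}/D\rfloor$, with $c$ small
enough that \eqref{main-bound} gives diameter at most $D$. Then
$B\ge D^{-K}e^{(d-1)D}$, by \eqref{sizes}.

Since $k\ge2q$ by \eqref{distinct}, there are at least $(2B)!$ gluings, and at least
half of all gluings satisfy the conclusion of Theorem~\ref{main}. Two gluings give
isomorphic $\G$-sets only if they are conjugate by an automorphism of the $A$-set
$\Omega$, and there are $B!\,k^B$ such automorphisms. The number of conjugacy classes
of subgroups $H\le\G$ with $\diam(H\backslash\HH^d)\le D$ is therefore at least
\begin{equation}\label{classes}
 \frac{(2B)!}{2\,B!\,k^B}\ \ge\ \frac12\Bigl(\frac Bk\Bigr)^B\ \ge\ 2^B .
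\end{equation}

Suppose that $H\backslash\HH^d$ is isometric to a given manifold
$\Lambda\backslash\HH^d$ of diameter at most $D$. Then $H=u\Lambda u^{-1}$ for an
isometry $u$. After conjugating $H$ within $\G$, we may take $u$ to lie in the fixed
compact set $\{u:|u|\le\diam(\G\backslash\HH^d)\}$. Let $u_1,u_2$ be two such
isometries, with $\|u_1-u_2\|\le e^{-7D}$. For $\gamma\in S_{3D}$, the elements
$\gamma_i:=u_i\gamma u_i^{-1}$ of $\G$ satisfy
$\|\gamma_1^{-1}\gamma_2-I\|\le Ke^{-D}$. Since $\G$ is a fixed discrete group, they
are equal when $D$ is large. Hence $u_1\Lambda u_1^{-1}=u_2\Lambda u_2^{-1}$. The
compact set can be covered by $e^{KD}$ sets of diameter $e^{-7D}$, so each isometry
class accounts for at most $e^{KD}$ of the classes counted in \eqref{classes}. Thus
$\NN_d(D)\ge2^Be^{-KD}$, which proves the lower bound.

\medskip
For the upper bound, we encode each manifold $M=\Lambda\backslash\HH^d$ of diameter
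at most $D$ by a list of matrices, and show that an approximation to the list
determines $M$. All constants now depend only on $d$. Fix $\delta>0$ such that
$6\delta$ is less than the Margulis constant. Choose a maximal $\delta$-separated
subset of $M$ containing the image of $o$, and lift it to a set $P\ni o$ in the ball
of radius $D$ about $o$. Then $P$ is $\delta$-separated, so $\#P\le Ke^{(d-1)D}$, and
every point of $\HH^d$ is within $\delta$ of $\Lambda P$.

Call $(p,p')\in P^2$ \emph{adjacent} if $\dist(p,\tau p')\le3\delta$ for some
$\tau\in\Lambda$, and choose one such element $\tau_{p,p'}$. For fixed $p$, the
points $\tau_{p,p'}p'$ are $\delta$-separated and lie in a ball of radius $3\delta$.
So there are at most $K\#P$ adjacent pairs. Also $|\tau_{p,p'}|\le2D+3\delta$.

By the Margulis lemma, the elements of $\Lambda$ that move $p$ by at most $6\delta$
generate a trivial or infinite cyclic group. Let $\zeta_p$ be a generator. An
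isometry of translation length $\ell>0$ moves a point at distance $t$ from its axis by
a distance $\ell'$ satisfying $\sinh(\ell'/2)\ge\cosh t\,\sinh(\ell/2)$. Since all
translation lengths are at least $e^{-K_0D}$, the axis of a non-trivial $\zeta_p$
passes within $KD$ of $p$, and hence within $KD$ of $o$. If $\zeta_p\ne1$ and
$\zeta_p^j$ moves $p$ by at most $6\delta$, then its translation length is at most
$6\delta$, and it follows that
\begin{equation}\label{powers}
 |j|\le e^{KD},\qquad |\zeta_p^i|\le KD\quad\text{whenever }|i|\le|j| .
\end{equation}
In particular, $|\zeta_p|\le KD$. Arrange the $\tau_{p,p'}$ and the $\zeta_p$ in a
list $\lambda_1,\dots,\lambda_J$, padded with identities so that
$J=\lceil Ke^{(d-1)D}\rceil$ does not depend on $M$.

We claim that each $\gamma\in S_{4D}$ is a word in the $\lambda_i^{\pm1}$ of length at
most $e^{KD}$, all of whose prefixes $g$ satisfy $|g|\le KD$. Divide $[o,\gamma o]$
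into $l\le KD$ segments of length at most $\delta$. Approximate the division points
to within $\delta$ by points $\gamma_ip_i\in\Lambda P$, with $\gamma_0=1$,
$\gamma_l=\gamma$ and $p_0=p_l=o$. Then $|\gamma_i|\le KD$, and
$\dist(p_{i-1},\gamma_{i-1}^{-1}\gamma_ip_i)\le3\delta$. The pair $(p_{i-1},p_i)$ is
thus adjacent, and $\gamma_{i-1}^{-1}\gamma_i\tau_{p_{i-1},p_i}^{-1}$ moves $p_{i-1}$
by at most $6\delta$. Hence
\[
 \gamma_i\ =\ \gamma_{i-1}\,\zeta_{p_{i-1}}^{\,j_i}\,\tau_{p_{i-1},p_i}
\]
for some $j_i$ satisfying \eqref{powers}, and the claim follows.

Now let $\Lambda'\backslash\HH^d$ be a second manifold of diameter at most $D$, whose
list satisfies $\|\lambda_i-\lambda_i'\|\le\eta:=e^{-K_1D}$ for all $i$. Here $K_1$
is a constant, to be chosen large. For $\gamma\in S_{4D}$, fix a word
$\gamma=f_1\cdots f_l$ as in the claim, with prefixes $w_i:=f_1\cdots f_i$. Let
$\phi(\gamma):=f_1'\cdots f_l'\in\Lambda'$ be the same word in the second list. Then
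\[
 \phi(\gamma)\gamma^{-1}\ =\ \prod_{i=1}^l w_{i-1}f_i'w_i^{-1}
 \ =\ \prod_{i=1}^l\bigl\{I+w_{i-1}(f_i'-f_i)w_i^{-1}\bigr\}.
\]
There are at most $e^{KD}$ factors, each within $\eta e^{KD}$ of $I$. Provided that
$K_1$ is large, it follows that
\[
 \|\phi(\gamma)-\gamma\|\ \le\ \eta e^{KD},
\]
with $K$ independent of $K_1$. If $\gamma_1\gamma_2=\gamma_3$ in $S_{4D}$, then
$\phi(\gamma_3)^{-1}\phi(\gamma_1)\phi(\gamma_2)$ is within $\eta e^{KD}$ of $I$. For
large $K_1$, it is therefore equal to $I$, by \eqref{discrete} applied to $\Lambda'$.
Thus $\phi$ extends to a homomorphism $\Lambda\to\Lambda'$.

Define $\phi'\colon\Lambda'\to\Lambda$ in the same way. If $\gamma\in S_{3D}$, then
$|\phi(\gamma)|<4D$, so $\gamma^{-1}\phi'(\phi(\gamma))$ is within $\eta e^{KD}$ of
$I$, and again equals $I$. Hence $\phi'\circ\phi$ is the identity, and by symmetry so
is $\phi\circ\phi'$. By Mostow rigidity, the two manifolds are isometric.

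Finally, the matrices of norm at most $e^{KD}$ can be partitioned into $e^{O(D)}$
sets of diameter at most $\eta$. We have shown that the sets containing
$\lambda_1,\dots,\lambda_J$ determine $M$ up to isometry. Hence
$\log\NN_d(D)=O(DJ)=O(De^{(d-1)D})$.
\end{proof}

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{0.5ex}

I. Agol (2013). The virtual Haken conjecture (with an appendix by I. Agol, D. Groves
and J. Manning). \emph{Doc. Math.} {\bf18}, 1045--1087.

G. N. Arzhantseva (2001). On quasiconvex subgroups of word hyperbolic groups.
\emph{Geom. Dedicata} {\bf87}, 191--208.

A. D. Barbour \& G. Reinert (2013). Approximating the epidemic curve.
\emph{Electron. J. Probab.} {\bf18}, no.~54.

N. Bergeron \& D. T. Wise (2012). A boundary criterion for cubulation.
\emph{Amer. J. Math.} {\bf134}, 843--859.

B. Bollob\'as \& W. Fernandez de la Vega (1982). The diameter of random regular
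graphs. \emph{Combinatorica} {\bf2}, 125--134.

B. H. Bowditch (1998). Cut points and canonical splittings of hyperbolic groups.
\emph{Acta Math.} {\bf180}, 145--186.

M. R. Bridson \& A. Haefliger (1999). \emph{Metric spaces of non-positive
curvature.} Springer.

R. Brooks (1988). Some remarks on volume and diameter of Riemannian manifolds.
\emph{J. Differential Geom.} {\bf27}, 81--86.

T. Budzinski, N. Curien \& B. Petri (2021). On the minimal diameter of closed
hyperbolic surfaces. \emph{Duke Math. J.} {\bf170}, 365--377.

M. Burger, T. Gelander, A. Lubotzky \& S. Mozes (2002). Counting hyperbolic
manifolds. \emph{Geom. Funct. Anal.} {\bf12}, 1161--1173.

Y. Cai \& Q. Luo (2026). On the minimal diameter of finite covers. arXiv:2608.12887.

M. Coornaert (1993). Mesures de Patterson--Sullivan sur le bord d'un espace
hyperbolique au sens de Gromov. \emph{Pacific J. Math.} {\bf159}, 241--270.

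F. Dahmani, D. Futer \& D. T. Wise (2019). Growth of quasiconvex subgroups.
\emph{Math. Proc. Cambridge Philos. Soc.} {\bf167}, 505--530.

F. Dal'Bo, J.-P. Otal \& M. Peign\'e (2000). S\'eries de Poincar\'e des groupes
g\'eom\'etriquement finis. \emph{Israel J. Math.} {\bf118}, 109--124.

R. Gitik, M. Mitra, E. Rips \& M. Sageev (1998). Widths of subgroups.
\emph{Trans. Amer. Math. Soc.} {\bf350}, 321--329.

F. Haglund \& D. T. Wise (2008). Special cube complexes.
\emph{Geom. Funct. Anal.} {\bf17}, 1551--1620.

J. Kahn \& V. Markovic (2012). Immersing almost geodesic surfaces in a closed
hyperbolic three manifold. \emph{Ann. of Math.} {\bf175}, 1127--1190.

L. Louder, D. B. McReynolds \& P. Patel (2017). Zariski closures and subgroup
separability. \emph{Selecta Math.} {\bf23}, 2019--2027.

A. Lubotzky (1996). Free quotients and the first Betti number of some hyperbolic
manifolds. \emph{Transform. Groups} {\bf1}, 71--82.

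J. Mathien \& B. Petri (2026). A sharper bound on the minimal possible diameter of a
closed hyperbolic surface. arXiv:2605.02686.

J. J. Millson (1976). On the first Betti number of a constant negatively curved
manifold. \emph{Ann. of Math.} {\bf104}, 235--247.

B. Petri (2017). Counting non-commensurable hyperbolic manifolds and a bound on
homological torsion. arXiv:1709.01873.

B. Petri (2020). \emph{Extremal problems and probabilistic methods in hyperbolic
geometry.} Lecture notes, Virtual Seminar on Geometry and Topology.

M. S. Raghunathan (1972). \emph{Discrete subgroups of Lie groups.} Springer.

A. Reznikov (1995). The volume and the injectivity radius of a hyperbolic manifold.
\emph{Topology} {\bf34}, 477--479.

J.-P. Serre (1980). \emph{Trees.} Springer.

R. Young (2005). Counting hyperbolic manifolds with bounded diameter.
\emph{Geom. Dedicata} {\bf116}, 61--65.

\endgroup
\end{document}
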